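\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sB}{\mathscr B}
\newcommand{\bs}{\backslash}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Log}{Log}

\newtheorem{Theorem}{Theorem}[section]
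\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{Stringy E-functions of symplectic moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Character varieties of surface groups, moduli spaces of semistable Higgs bundles, and moduli spaces of sheaves on K3 surfaces have symplectic singularities which usually admit no crepant resolution. Batyrev's stringy E-function stands in for the Hodge numbers of the missing resolution. Earlier computations of it for these singular spaces were confined to rank two.

We give a closed formula in every rank. It is a finite sum of BPS invariants, with universal coefficients that count polar parts of elements in extensions of a local field. The proof uses no explicit resolution. We compute $p$-adic volumes by taking Euler characteristics of affine Springer fibres in a Bruhat--Tits building and applying stationary phase.
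\end{abstract}

\maketitle

\section{Introduction}

\subsection{The moduli spaces}
Fix $g\ge2$. We consider four families of complex moduli stacks $\fM_n$, indexed by an integer $n\geq 1$ which we call the \textbf{size}.
\begin{enumerate}
\item The \textbf{loop quiver}: $\fM_n=[\Phi^{-1}(0)/GL_n]$, where
$$\Phi:\mathfrak{gl}_n^{2g}\to\mathfrak{sl}_n,\qquad \Phi(c)=\sum_{i=1}^g[c_{2i-1},c_{2i}].$$
\item Representations of dimension $n$ of the fundamental group of a closed oriented surface of genus $g$.
\item Semistable Higgs bundles of rank $n\rho$ and degree $n\rho'$ on a smooth projective curve $C$, where $\gcd(\rho,\rho')=1$ and $g-1=(g_C-1)\rho^2$. The case of degree zero is $(\rho,\rho')=(1,0)$.
\item Gieseker semistable sheaves on a projective K3 surface with Mukai vector $n\mathbf v$, where $\mathbf v$ is primitive and $\mathbf v^2=2g-2$. We assume that $\fM_1\neq\emptyset$ and that the polarization is generic, so that all stable factors have Mukai vector in $\mathbb N\mathbf v$.
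\end{enumerate}
Let $M_n$ be the moduli space of polystable objects. It has dimension $2\kappa+2$, where
$$\kappa=(g-1)n^2 .$$
It has a crepant resolution only if $n=1$ or $g=n=2$ (see \cite{KLS,BS}).

Let $E(Y)\in\Z[u,v]$ denote the Hodge--Deligne polynomial and put $\LL=uv$. Given a log resolution of $M_n$ with exceptional divisors $D_j$, discrepancies $a_j$ and open strata $D_J^\circ$, Batyrev \cite{Ba} defined
\begin{equation}\label{eq:Est}
E_{st}(M_n)=\sum_J E(D_J^\circ)\prod_{j\in J}\frac{\LL-1}{\LL^{a_j+1}-1}.
\end{equation}
Kiem and Yoo \cite{KY} studied this function for Higgs bundles of rank two and trivial determinant, using Kirwan's desingularization. In higher rank that resolution is not explicit enough to evaluate (\ref{eq:Est}), and to our knowledge no formula was known for any $n\ge3$. In this paper we compute $E_{st}(M_n)$ for all $n$.

\subsection{BPS invariants}
The input to our formula is the sequence $\Omega_m(u,v)$ defined by the plethystic logarithm
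$$\sum_{m\ge1}\Omega_mz^m=(1-\LL^{-1})\Log\Big(1+\sum_{m\ge1}\LL^{-(g-1)m^2}E(\fM_m)z^m\Big).$$
These \textbf{BPS invariants} are Laurent polynomials \cite{DHS}. For the loop quiver, $\Omega_m$ is the Kac polynomial of the quiver with $g$ loops \cite{Mo1}. For character varieties, Hausel and Rodriguez-Villegas \cite{HRV} give
$$\sum_m\Omega_mz^m=\frac{(\LL-1)^2}{\LL}\Log\sum_\lambda z^{|\lambda|}\prod_{\square\in\lambda}\bigg(\frac{(1-\LL^{\mathrm{hook}(\square)})^2}{\LL^{2\,\mathrm{leg}(\square)+1}}\bigg)^{g-1},$$
where $\lambda$ runs over all partitions. For Higgs bundles, $\LL^{(g-1)m^2+1}\Omega_m$ is the E-polynomial of the smooth moduli space of rank $m\rho$ and degree $1$, which is known explicitly \cite{MS,Me}.

\subsection{The formula}
Let $\pi_j(q)=\frac1j\sum_{k|j}\mu(j/k)(q^k-1)$, the number of closed points of degree $j$ of $\mathbb G_m$ over $\F_q$.

\begin{Definition}
A \textbf{chain} of type $(e,f)$ consists of an integer $\ell\geq0$, rational numbers $r_1>\dots>r_\ell>r_{\ell+1}=0$ and positive integers $1=f_0\,|\,f_1\,|\cdots|\,f_\ell=f$, subject to the following conditions. If $e_i$ is the least common denominator of $r_1,\dots,r_i$ and $d_i=e_if_i$, then $e_\ell=e$ and $1=d_0<d_1<\dots<d_\ell$. The chain is \textbf{reduced} if $r_i-r_{i+1}\le1$ for all $i$.
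\end{Definition}

There are finitely many reduced chains of each type. For $ef\,|\,n$, we sum over them to get a rational function
\begin{equation}\label{eq:P}
P_{e,f}(q)=f\sum q^{-\lfloor r_1\rfloor}\prod_{i=1}^\ell
\frac{\pi_{f_i/f_{i-1}}(q^{f_{i-1}})\;q^{\,f_i(e_ir_i-\lfloor e_ir_{i+1}\rfloor-1)-\kappa r_i(1/d_{i-1}-1/d_i)}}{1-q^{(d_i-1)(1-\kappa/d_i)}} .
\end{equation}
It depends on $g$ and $n$ only through $\kappa$, and $P_{1,1}=1$. Our main result is proved in section \ref{se:Hodge}.

\begin{Theorem}\label{th:main}
In each of the four families, and for every $n$,
$$E_{st}(M_n)=\LL^{\kappa+1}\sum_{efh\,|\,n}\frac{1-\LL^{-1}}{1-\LL^{-fh}}\;P_{e,f}(\LL)\;\Omega_{n/efh}(u^{fh},v^{fh}).$$
The sum is over triples of positive integers $e,f,h$.
\end{Theorem}

\begin{Example}\label{eg:prime}
Suppose that $n$ is prime and put $t=\LL^{-(g-1)(n-1)}$. Then
$$\frac{E_{st}(M_n)}{\LL^{\kappa+1}}=\Omega_n+\frac{(1-\LL^{-1})(1-t^n)}{(1-\LL^{-n})(1-\LL^{n-1}t^n)}\,\Omega_1(u^n,v^n)+\frac{(\LL-1)\sum_{j=1}^{n-1}\LL^{j-1}t^j}{1-\LL^{n-1}t^n}\,\Omega_1 .$$
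\end{Example}

\subsection{$p$-adic volumes}
Theorem \ref{th:main} comes from a pointwise statement over a $p$-adic field $F$, with ring of integers $\cO$ and residue field $\F_q$. Let $M_n(\cO)^\natural$ be the set of $\cO$-points $y$ that are stable over $F$. It carries a canonical measure $\nu$. Each $y$ has a reduction $\bar y\in M_n(\F_q)$. The obstruction to representing $y$ by an object over $F$ is a Brauer class, with invariant $\inv(y)\in\frac1n\Z/\Z$. The remaining notation is explained in section \ref{se:setup}.

\begin{Theorem}\label{th:padic}
Assume that $p$ is sufficiently large; for the loop quiver, $p>n$ suffices. For every $b\in\Z$ and every function $\eta$ on $M_n(\F_q)$,
\begin{multline*}
\int_{M_n(\cO)^\natural}\eta(\bar y)\exp(2\pi i\,b\inv(y))\,d\nu\\
=\sum_{efh\,|\,\gcd(b,n)}\frac{1-q^{-1}}{1-q^{-fh}}\,P_{e,f}(q)\sum_{y'\in M_{n/efh}(\F_{q^{fh}})}\BPS_{q^{fh}}(y')\;\eta\big(\Nm_{fh}(y')^{\oplus e}\big).
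\end{multline*}
\end{Theorem}

The stringy E-function corresponds to $b=0$, where every term survives. When $b$ is prime to $n$, only one term remains.

\subsection{Idea of the proof}
All four families have the same singularities, so we may work with the loop quiver. A point of $M_n(\cO)^\natural$ is then a tuple $c$ in a central simple algebra. The lattice chains preserved by $c$ form a compact convex subset of a building. Its Euler characteristic is $1$, and this expresses the volume of $M_n(\cO)^\natural$ as an alternating sum of volumes of subsets of $\Phi^{-1}(0)$.

Since $\Phi^{-1}(0)$ is singular, these volumes are not point counts, and we do not compute them individually. We impose the equation $\Phi=0$ with a Lagrange multiplier $X$ and take the alternating sum first. It vanishes unless the polar part of $X$ generates a field $K$. In that case it descends to a point count over an extension of the residue field of $K$. The functions $P_{e,f}$ count these polar parts.

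\subsection{Relation to earlier work}
Besides \cite{KY}, stringy E-functions of rank two sheaves on K3 surfaces were analyzed by Choy and Kiem \cite{CK} in order to exclude crepant resolutions. Abelian character varieties are treated by Florentino, Gonz\'alez-Prieto and Zamora \cite{FGZ}, and gerbe-corrected E-functions by Groechenig and Sundbo \cite{GS}.

Carocci, Orecchia and Wyss \cite{COW} introduced integrals of the kind appearing in Theorem \ref{th:padic}, and predicted that a suitable twist computes the BPS function. Groechenig, Wyss and Ziegler \cite{GWZ1} proved this for smooth stacks. The use of convex subsets of a building to correct the overcounting of integral points is theirs; they use Ehrhart series where we use the Euler--Poincar\'e sums of Kottwitz \cite{Ko}. As we understand it, their sequel \cite{GWZ2}, which we have not been able to consult, proves the prediction for 2-Calabi--Yau categories and describes the local structure of the stacks at large primes. We therefore claim no novelty for the case $\gcd(b,n)=1$ or for Proposition \ref{pr:transfer}. Our contribution is the formula for general $b$, and above all for $b=0$.

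Fourier transforms of moment map equations were used by Hausel \cite{Ha} over finite fields. Our descent along leading terms follows the ideas of Howe \cite{Ho} and Kim--Murnaghan \cite{KM}.

\section{The setup}\label{se:setup}

\subsection{Local structure}\label{se:inputs}
We will use three known results.

(a) The map $\Phi$ is flat, $\Phi^{-1}(0)$ is integral, and its general point is a simple module \cite{CB}. Moreover, $\Phi^{-1}(0)$ has rational singularities \cite{Bu,Ve}. By homogeneity and the openness of this property, so does every fibre of $\Phi$.

(b) Let $\cE=\bigoplus_{i\in I}\cE_i^{m_i}$ be polystable, with the $\cE_i$ distinct, stable and of size $n_i$. Then
$$\dim\Ext^1(\cE_i,\cE_j)=2\delta_{ij}+(2g-2)n_in_j,$$
and $U=\Ext^1(\cE,\cE)$ is a symplectic representation of $H=\Aut\cE$. Let $Q\subset U$ be the zero fibre of its moment map, the Yoneda square. \'Etale locally on the moduli spaces, $\fM_n\to M_n$ near $\cE$ is isomorphic to $[Q/H]\to Q\git H$ near $0$ \cite[Theorem 5.11]{Da}.

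(c) The variety $M_n$ is normal with symplectic singularities. The stable locus $M_n^s$ is smooth and symplectic, and its complement has codimension at least $2$. For the local models in (b), this is in \cite{BS}.

\subsection{Counting functions}
Fix $n$. Choose a subring $\Lambda\subset\C$, smooth over $\Z$, over which the following are defined: GIT presentations $\fM_m=[R_m/GL_{N_m}]\to M_m$ for $m\le n$, the direct sum maps, and a nowhere vanishing top form $\omega$ on $M_n^s$. We localize $\Lambda$ whenever necessary. The phrase ``$p$ is sufficiently large'' means that we are given a homomorphism $\Lambda\to\cO$ for a suitable such $\Lambda$.

Direct sum makes $\bigsqcup_mM_m(\F_q)$ into a graded monoid. We work in its monoid algebra, modulo sizes greater than $n$. Summing the $k$ Frobenius conjugates gives a homomorphism $\Nm_k:M_m(\F_{q^k})\to M_{km}(\F_q)$.

For $y\in M_m(\F_q)$, let $\St_q(y)$ be $q^{-(g-1)m^2}$ times the groupoid cardinality of the set of points of $\fM_m(\F_q)$ over $y$. We regard $\St_q$ as an element of the monoid algebra with constant term $1$, and define
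\begin{equation}\label{eq:BPS}
\BPS_q=(1-q^{-1})\sum_{k\ge1}\frac{\mu(k)}k\Nm_k\log\St_{q^k}.
\end{equation}
Summing over $M_m(\F_q)$ gives the point-counting version of $\Omega_m$.

\subsection{Measures}
Let $\varpi$ be a uniformizer of $F$, with $\val\varpi=1$ and $|\varpi|=q^{-1}$. We set $\nu=q^{\kappa+1}|\omega|$, where $|\omega|$ is normalized so that the residue disc of a smooth point has volume $q^{-\dim M_n}$.

Fix an additive character $\psi$ of $F$ which is trivial on $\varpi\cO$ and nontrivial on $\cO$. A subspace of a semisimple $F$-algebra on which the reduced trace form is nondegenerate receives the Haar measure that is self-dual for $\psi(\tr aa')$. Thus a lattice and its dual have reciprocal volumes, and $\vol\cO=q^{1/2}$. Unit groups receive the corresponding multiplicative measures, and quotients receive quotient measures.

In sections \ref{se:building}--\ref{se:loop} we assume that $p>n$. An extension $K/F$ of degree at most $n$ is then tame, so $\psi\circ\tr_{K/F}$ satisfies the same conditions over $K$. If $K/F$ has ramification index $e$ and residue degree $f$, then
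\begin{equation}\label{eq:volK}
\frac{\vol\cO_K}{\vol\cO\cdot\vol(K^\times/F^\times)}=\frac{1-q^{-1}}{e(1-q^{-f})}.
\end{equation}

\section{Springer fibres in the building}\label{se:building}

\subsection{Norms}
Let $A=\End_D(V)$ be a central simple $F$-algebra of degree $n$, with $D$ a division algebra, and let $G=A^\times/F^\times$. We recall some facts from \cite{BT,BL}.

A point $x$ of the building $\sB$ of $G$ is an additive $D$-norm $\alpha$ on $V$, up to a constant. It defines
$$\val_x(a)=\min_{w\ne0}\big(\alpha(aw)-\alpha(w)\big),\qquad A_{x,r}=\{a:\val_x(a)\ge r\}.$$
We define $A_{x,r+}$ by strict inequality. In an apartment, $\val_x(a)=\min_{i,j}(\val a_{ij}+x_i-x_j)$. So $\val_x(a)$ is concave in $x$. For fixed $x$ its values form a discrete set, and $\val_x-\val_{x'}$ is bounded. The filtration $A_{x,\bullet}$ is multiplicative, with associated graded algebra $\mathrm{gr}_xA$. The lattice dual to $A_{x,r}$ is $A_{x,(-r)+}$.

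Let $K\subset A$ be a subfield with centralizer $B$. The points $x$ with $\val_x|_K=\val$ form the building of $B$. For such $x$, the filtration induced on $B$ is its own filtration, with indices rescaled by the ramification index.

We say that $c\in A^{2g}$ is \textbf{generating} if it generates the algebra $A$. Such tuples have full measure, and $G$ acts freely and properly on them. We say that $c$ is \textbf{integral} if all words in $c$ have integral reduced characteristic polynomial. Define
$$\sB^c=\{x\in\sB:c\in A_{x,0}^{2g}\}.$$
The facets of $\sB^c$ of a given type are the points of a generalized affine Springer fibre, in the sense of \cite{GKM}.

\begin{Lemma}\label{le:finite}
If $c$ is generating, then $\sB^c$ is a finite convex subcomplex of $\sB$. It is nonempty if and only if $c$ is integral.
\end{Lemma}

\begin{proof}
Convexity follows from concavity of $\val_x$. If $\sB^c\ne\emptyset$, then $c$ is clearly integral. Conversely, let $c$ be integral, and let $L$ be the lattice spanned by a basis of $A$ consisting of words in $c$. Then $\cO\langle c\rangle$ lies in the trace dual of $L$. So it is an order, and is contained in a maximal one. Every order containing $\cO\langle c\rangle$ lies between $L$ and its trace dual, so there are finitely many of them.
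\end{proof}

\subsection{Alternating sums}
By a \textbf{cell} we mean an open cell of a $G$-invariant polyhedral subdivision of $\sB$. Given $r$, we can choose the subdivision so that $A_{x,0}$ and $A_{x,-r}$ are constant on cells. When $r\in\Z$, the facets will do.

\begin{Lemma}\label{le:EP}
Let $H$ be $G$ or a maximal torus of $G$, acting freely and properly on a $p$-adic manifold $N$ with invariant measure. Let $Y$ be a union of finitely many $H$-orbits of cells. Suppose that each $c\in N$ is equivariantly assigned a compact convex union of cells $Y_c\subset Y$, and that each $N_\sigma=\{c:\sigma\subset Y_c\}$ has finite volume. Then for every bounded measurable $H$-invariant function $\phi$,
$$\int_{H\bs\{c\,:\,Y_c\ne\emptyset\}}\phi=\sum_{\sigma\in H\bs Y}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\int_{N_\sigma}\phi ,$$
where $H_\sigma$ is the stabilizer of the cell $\sigma$.
\end{Lemma}

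\begin{proof}
A nonempty $Y_c$ is contractible, so $\sum_{\sigma\subset Y_c}(-1)^{\dim\sigma}=1$. Multiply by $\phi(c)$ and integrate over $H\bs N$. The orbit of $\sigma$ contributes $(-1)^{\dim\sigma}\int_{H_\sigma\bs N_\sigma}\phi$.
\end{proof}

\section{Stationary phase}\label{se:phase}

Throughout this section, $\eta$ is a bounded $G$-invariant function on $\bigcup_xA_{x,0}^{2g}$. We assume that its restriction to each $A_{x,0}^{2g}$ depends only on the image $\bar c$ of $c$ in $\mathrm{gr}_xA$.

Let $X\in A$ be regular semisimple. Put $\ft=F[X]$ and $T=\ft^\times/F^\times$. The \textbf{depth} $\delta(X)$ is minus the smallest valuation of an eigenvalue of $X$. For generating integral $c$, let
$$r(c)=\min_{x\in\sB^c}\big(-\val_xX\big)\ \ge\ \delta(X).$$
There is a subdivision of $\sB$, whose vertices have bounded denominators, such that $x\mapsto\val_xX$ is affine on each cell. So the values of $r(c)$ form a discrete set. For $r\ge0$, define
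$$\Theta_r(X)=\int_{T\bs\{c\,:\,r(c)\le r\}}\eta(c)\,\psi(\tr X\Phi(c))\,dc .$$
Since the conjugacy class of $X$ is closed, $Y=\{x:\val_xX\ge-r\}$ is a union of finitely many $T$-orbits of cells. Lemma \ref{le:EP}, with $Y_c=Y\cap\sB^c$, gives
\begin{equation}\label{eq:Theta}
\Theta_r(X)=\sum_{\sigma\in T\bs Y}\frac{(-1)^{\dim\sigma}}{\vol T_\sigma}I_\sigma,\qquad I_x=\int_{A_{x,0}^{2g}}\eta(c)\,\psi(\tr X\Phi(c))\,dc .
\end{equation}

\subsection{Independence of the truncation}

\begin{Proposition}\label{pr:indep}
The number $\Theta_r(X)$ is zero for $r<\delta(X)$, and is independent of $r$ for $r\ge\max(0,\delta(X))$.
\end{Proposition}

We need two lemmas. In both, $r>0$ and $x\in Y$, and $\bar X$ is the image of $X$ in degree $-r$ of $\mathrm{gr}_xA$.

\begin{Lemma}\label{le:phase}
Let $\phi$ be a function on $A_{x,0}^{2g}$ which depends only on $\bar c$, and which vanishes whenever $\bar c$ commutes with $\bar X$. Then $\int\phi(c)\psi(\tr X\Phi(c))\,dc=0$.
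\end{Lemma}

\begin{proof}
For $a\in A_{x,r}^{2g}$ we have $\phi(c+a)=\phi(c)$ and
$$\tr X\Phi(c+a)=\tr X\Phi(c)+\sum_i\tr\big(a_{2i-1}[c_{2i},X]+a_{2i}[X,c_{2i-1}]\big)+\tr X\Phi(a).$$
The character $\psi$ is trivial on the last term, because $X\Phi(a)\in A_{x,r}$. The middle term defines a character of $A_{x,r}^{2g}$. It is trivial only if every $[X,c_i]$ lies in $A_{x,(-r)+}$. So the integral over each coset of $A_{x,r}^{2g}$ vanishes.
\end{proof}

\begin{Lemma}\label{le:leading}
Let $c\in A_{x,0}^{2g}$ be generating. Then $r(c)<r$ if and only if, for some $N$, every word in $\bar c$ and $\bar X$ containing $\bar X$ exactly $N$ times is zero in $\mathrm{gr}_xA$.
\end{Lemma}

\begin{proof}
For a word $a$ in $c$ and $X$, let $j(a)$ be the number of occurrences of $X$. Suppose that $x'\in\sB^c$ and $\val_{x'}X\ge-r+\epsilon$ with $\epsilon>0$. Then $\val_x(a)\ge j(a)(-r+\epsilon)-C$ for a constant $C$. Any $N>C/\epsilon$ works.

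Conversely, suppose that the words vanish. By discreteness, there is $\epsilon>0$ such that $\val_x(a)\ge N(-r+\epsilon)$ whenever $j(a)=N$. Hence $\val_x(a)\ge j(a)(-r+\epsilon)-N\epsilon$ for all words. If $\alpha$ represents $x$, put
$$\alpha'(w)=\inf_a\big(\alpha(aw)+j(a)(r-\epsilon)\big),$$
allowing the empty word. This is a norm, with $\alpha-N\epsilon\le\alpha'\le\alpha$. It defines a point $x'\in\sB^c$ with $\val_{x'}X\ge-r+\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:indep}]
The first claim is clear. For the second, let $r>\max(0,\delta(X))$. We must show that the locus $r(c)=r$ contributes zero. By Lemma \ref{le:EP}, it is enough to show that for $x\in Y$, the part of $I_x$ where $r(c)=r$ vanishes.

By Lemma \ref{le:leading}, this condition on $c$ depends only on $\bar c$, away from a null set. Since $r>\delta(X)$, the element $\bar X$ is nilpotent. If $\bar c$ commutes with $\bar X$, the same lemma therefore gives $r(c)<r$. Now apply Lemma \ref{le:phase}.
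\end{proof}

We write $\Theta^A(X)$ for the value of $\Theta_r(X)$ at large $r$. It does not change when we add an element of $F$ to $X$, since $\tr\Phi(c)=0$.

\subsection{Descent}
Call two homomorphisms $\tau,\tau':\ft\to\bar F$ equivalent if $\tau X-\tau'X$ is integral. Let $K_X\subset\ft$ be the subalgebra of elements on which equivalent homomorphisms agree.

\begin{Proposition}\label{pr:descent}
If $K=K_X$ is not a field, then $\Theta^A(X)=0$. If it is a field, with centralizer $B$, then
$$\Theta^A(X)=\frac{|\det(\ad X\,|\,A/B)|^{-g}}{\vol(K^\times/F^\times)}\;\Theta^B(X).$$
Here $\Theta^B$ is formed over $K$, using the restriction of $\eta$.
\end{Proposition}

\begin{proof}
We use induction on $n$. We may assume that $\tr X=0$. If $\delta(X)\le0$, then $K=F$ and there is nothing to prove. So let $r=\delta(X)>0$, and compute $\Theta^A(X)$ by (\ref{eq:Theta}) with this value of $r$.

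\medskip\noindent\textbf{The leading term.}
The eigenvalues of $X$ lie in tame extensions. Hence the limit
$$s=\lim_{j\to\infty}\varpi^{\,r(q^{j!}-1)}X^{q^{j!}}\in\ft$$
exists. If $\val\tau X>-r$, then $\tau s=0$. Otherwise $\tau s$ is the unique element with $\tau X/\tau s$ a principal unit and $(\tau s)^N=\varpi^{-rN}$, for a suitable $N$ prime to $p$ with $rN\in\Z$. Thus $\tau s\ne\tau's$ if and only if $\val(\tau X-\tau'X)=-r$, and so $F[s]\subset K$. Also $s\notin F$, since otherwise $\tr X$ would have valuation $-r$.

Let $x\in Y$. The formula for $s$ shows that $\val_xs\ge-r$. The roots of $t^{N+1}-\varpi^{-rN}t$ have valuation at least $-r$, and their differences have valuation exactly $-r$. By Lagrange interpolation, each $a\in F[s]$ can be written as $\sum_{i=0}^N\lambda_is^i$ with $\lambda_i\in F$ and $\val\lambda_i-ir\ge\min_\tau\val\tau a$. This gives
\begin{equation}\label{eq:spectral}
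\val_x(a)=\min_\tau\val\tau a\qquad(a\in F[s],\ x\in Y),
\end{equation}
since the inequality $\le$ always holds.

\medskip\noindent\textbf{The Gaussian integral.}
Write $A=B'\oplus C$, where $B'$ is the centralizer of $s$ and $C$ is its orthogonal complement. The eigenvalues of $\ad X$ have valuation greater than $-r$ on $B'$, and equal to $-r$ on $C$. The operator $\gamma=\varpi^{rN}(\ad X)^N$ preserves every $A_{x,t}$, and $\gamma^{j!}$ converges to the projection onto $C$. So $A_{x,t}=B'_{x,t}\oplus C_{x,t}$. Since $\det(\gamma|C)$ is a unit, $\ad X$ maps $C_{x,t}$ onto $C_{x,t-r}$ for all $t$.

Decompose $c=c'+c''$ accordingly. Then $\tr X\Phi(c)=\tr X\Phi(c')+\tr X\Phi(c'')$. If $\bar c$ commutes with $\bar X$, then $\bar c''=0$. So Lemma \ref{le:phase} allows us to replace $\eta(c)$ by $\eta(c')$ in $I_x$. The integral over $c''$ is the $g$th power of
$$\int_{C_{x,0}^2}\psi(\tr [X,a]a')\,da\,da'=\vol(C_{x,0})\vol\big((\ad X)^{-1}C_{x,0+}\big)=|\det(\ad X|C)|^{-1}.$$
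We conclude that
\begin{equation}\label{eq:Gauss}
I_x=|\det(\ad X|C)|^{-g}\int_{(B'_{x,0})^{2g}}\eta(c')\,\psi(\tr X\Phi(c'))\,dc' .
\end{equation}

\medskip\noindent\textbf{The split case.}
Suppose that $F[s]$ contains an idempotent $\varepsilon\ne0,1$, so that $K$ is not a field. By (\ref{eq:spectral}), every norm in $Y$ splits along $V=\varepsilon V\oplus(1-\varepsilon)V$. Adding a constant to the norm on the first summand defines a flow on $Y$. This flow preserves $B'_{x,0}$, and so it preserves $I_x$ by (\ref{eq:Gauss}).

Let $\Gamma\subset T$ be generated by the elements $\varpi\varepsilon'+1-\varepsilon'$, for the idempotents $\varepsilon'$ of $\ft$. It is discrete, cocompact and torsion-free. So (\ref{eq:Theta}) equals $\vol(T/\Gamma)^{-1}$ times the integral of $I_x$ against the Euler characteristic on the compact polyhedron $\Gamma\bs Y$. The flow induces a circle action on $\Gamma\bs Y$ without fixed points. Every level set of $I_x$ is invariant, and thus has compactly supported Euler characteristic zero. Hence $\Theta^A(X)=0$.

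\medskip\noindent\textbf{The field case.}
Suppose that $K'=F[s]$ is a field. By (\ref{eq:spectral}), $Y$ lies in the building of $B'$, and it is the set attached to $X$ in that building. The compact group $K'^\times/F^\times$ acts trivially on $Y$. So (\ref{eq:Theta}) and (\ref{eq:Gauss}) give the formula of the proposition with $(K',B')$ in place of $(K,B)$. The algebra $K_X$ is the same whether formed over $F$ or over $K'$, and both constants in the formula are multiplicative in towers. The induction hypothesis for $B'$ completes the proof.
\end{proof}

\section{The loop quiver}\label{se:loop}

In this section we prove Theorem \ref{th:padic} for the loop quiver.

\subsection{Fourier transform}
The simple modules in $\Phi^{-1}(0)$ form a $PGL_n$-torsor over $M_n^s$. Hence $M_n^s(F)$ is the disjoint union, over the $n$ central simple algebras $A$ of degree $n$, of the sets
$$G\bs\{c\in A^{2g}\text{ generating}:\Phi(c)=0\}.$$
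On this piece $\inv$ is the invariant of $A$. The $\cO$-points correspond to the integral tuples.

Let $A^0$ be the trace zero part of $A$. We take $\omega$ to be the quotient of the standard volume form on $\mathfrak{gl}_n^{2g}$ by those on $\mathfrak{sl}_n$ and $PGL_n$. Then $\nu$ is the quotient of our measures on $A^{2g}$, $A^0$ and $G$. Indeed, all of these measures are determined by the trace form, which is compatible with twisting.

The reduction of an integral tuple is the semisimple module of the free algebra whose characteristic polynomials are the reductions of those of $c$. We extend the function $\eta$ of Theorem \ref{th:padic} by zero to all semisimple modules, and regard it as a function of $c$. If $D$ has degree $k$ and $c\in A_{x,0}^{2g}$, then $A_{x,0}/A_{x,0+}=\prod_i\Mat_{n_i}(\F_{q^k})$ and the reduction of $c$ is $\bigoplus_i\Nm_k$ of the semisimplified components of $\bar c$. So $\eta$ satisfies the hypotheses of section \ref{se:phase}.

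Let $V^A$ be the integral of $\eta$ over the piece of $M_n(\cO)^\natural$ attached to $A$. For an integer $r\ge0$, define
\begin{equation}\label{eq:Zr}
Z^A_r=\sum_{\sigma\in G\bs\sB}\frac{(-1)^{\dim\sigma}}{\vol G_\sigma}\cdot\frac1{\vol A^0_{\sigma,r+}}\int_{c\in A_{\sigma,0}^{2g},\ \Phi(c)\in A_{\sigma,r+}}\eta(c)\,dc ,
\end{equation}
where $\sigma$ runs over facets.

\begin{Lemma}\label{le:Fourier}
We have $V^A=\lim_{r\to\infty}Z_r^A$ and
$$Z^A_r=\frac1{q^r\vol\cO}\int_{\delta(X)\le r}\Theta^A(X)\,d[X].$$
Here the integral is over regular semisimple conjugacy classes, and $d[X]$ is given locally on each Cartan subalgebra $\ft$ by $|\det(\ad X\,|\,A/\ft)|\,dX$.
\end{Lemma}

\begin{proof}
We use the following theorem of Aizenbud and Avni \cite[\S3]{AA}. Consider a flat map of smooth varieties over $F$ whose geometric fibres are reduced with rational singularities. The push-forward of a smooth compactly supported measure then has a continuous density. Its value at a point is the Gelfand--Leray integral over the smooth part of the fibre.

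By section \ref{se:inputs}(a), this applies to $\Phi:A^{2g}\to A^0$, and almost all points of the zero fibre are generating. So the last factor in (\ref{eq:Zr}), with its denominator, tends to the integral of $\eta$ over $\Phi^{-1}(0)\cap A_{\sigma,0}^{2g}$, which is finite. The first claim now follows from Lemmas \ref{le:finite} and \ref{le:EP}.

Since $p\nmid n$, we have $A_{\sigma,-r}=\varpi^{-r}\cO\oplus A^0_{\sigma,-r}$. By Fourier inversion, the same factor equals
$$\frac1{q^r\vol\cO}\int_{A_{\sigma,0}^{2g}\times A_{\sigma,-r}}\eta(c)\,\psi(\tr X\Phi(c))\,dc\,dX .$$
Apply Lemma \ref{le:EP} to pairs $(c,X)$, and then the Weyl integration formula to $X$. This gives $q^r\vol\cO\cdot Z_r^A=\int\Theta_r(X)\,d[X]$. We conclude by Proposition \ref{pr:indep}.
\end{proof}

\subsection{Depth zero}
For an element $S$ of the monoid algebra, write $\langle\eta,S\rangle=\sum_{y\in M_n(\F_q)}\eta(y)S(y)$.

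\begin{Lemma}\label{le:zero}
If $D$ has degree $k$, then $Z_0^A=\frac1k(1-q^{-1})\langle\eta,\Nm_k\log\St_{q^k}\rangle$.
\end{Lemma}

\begin{proof}
The orbits of facets of dimension $\ell-1$ are indexed by compositions $(n_1,\dots,n_\ell)$ of $n/k$, up to rotation. Let $\bar A=\prod_i\Mat_{n_i}(\F_{q^k})$, and let $s$ be the number of rotations fixing the composition. By self-duality, $\vol A_{\sigma,0+}=|\bar A|^{-1/2}$ and $\vol A^0_{\sigma,0+}=q^{1/2}|\bar A|^{-1/2}$. The image of $A_{\sigma,0}^\times$ has index $ks$ in $G_\sigma$, so
$$\vol G_\sigma=\frac{ks\,|\bar A^\times|\,|\bar A|^{-1/2}}{q^{1/2}(1-q^{-1})}.$$
The term of $\sigma$ in (\ref{eq:Zr}) is therefore
$$(-1)^{\ell-1}\frac{1-q^{-1}}{ks}\cdot\frac{|\bar A|^{1-g}}{|\bar A^\times|}\sum_{\bar c\in\bar A^{2g},\ \Phi(\bar c)=0}\eta(\bar c).$$
Summing over rotation classes with weight $1/s$ is the same as summing over compositions with weight $1/\ell$. The result is the expansion of the logarithm.
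\end{proof}

\subsection{Polar types}

\begin{Definition}
A \textbf{polar type} is an isomorphism class of pairs $(K,\theta)$, where $K/F$ is a field extension of degree $d\le n$ and $\theta\in K/\cO_K$, such that $\tau\theta-\tau'\theta$ is non-integral for all distinct embeddings $\tau,\tau':K\to\bar F$. Its \textbf{weight} is
$$w(\theta)=-d^{-2}\sum_{\tau\ne\tau'}\val(\tau\theta-\tau'\theta).$$
It is \textbf{normalized} if $\tr_{K/F}\theta=0$ in $F/\cO$.
\end{Definition}

Since $p\nmid d$, translation by $F/\cO$ acts freely on polar types, and each orbit contains exactly one normalized type.

\begin{Lemma}\label{le:count}
Let $ef\,|\,n$. Then $P_{e,f}(q)=f\sum q^{-\kappa w(\theta)}$, summed over the normalized polar types with ramification index $e$ and residue degree $f$.
\end{Lemma}

\begin{proof}
Call $\xi\in\bar F^\times$ a monomial if $\xi^N\in\varpi^\Z$ for some $N$ prime to $p$. Every element of a tame extension $K$ is uniquely a sum of monomials in $K$ with distinct valuations \cite{Ho}. So polar types of degree $d$ are Galois orbits, of size $d$, of finite sums $\theta=\sum_{r>0}\xi_r$, where $\xi_r$ is zero or a monomial of valuation $-r$.

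Adjoin the $\xi_r$ to $F$ in order of decreasing $r$. The field grows at certain values $r_1>\dots>r_\ell$, giving a tower $F=K_0\subsetneq\dots\subsetneq K_\ell=K$. With $f_i$ the residue degree of $K_i$, this is a chain of type $(e,f)$. Exactly $d^2(1/d_{i-1}-1/d_i)$ ordered pairs of conjugates of $\theta$ first differ at $r_i$. Thus
$$w(\theta)=\sum_ir_i(1/d_{i-1}-1/d_i).$$

Let us count the types with a given chain and with $\val\theta\ge-R$, for a large integer $R$.
\begin{itemize}
\item The terms with $r>r_1$ lie in $F$, and can be chosen in $q^{R-\lfloor r_1\rfloor}$ ways.
\item Put $e'=e_i/e_{i-1}$, and let $\varpi'$ be a monomial uniformizer of $K_{i-1}$. Then $\zeta=\xi_{r_i}^{e'}\varpi'^{\,e_ir_i}$ is a root of unity of order prime to $p$, and $\xi_{r_i}$ has degree $e'$ over $K_{i-1}(\zeta)$. So the conjugacy classes of $\xi_{r_i}$ over $K_{i-1}$ correspond to those of $\zeta$. There are $\pi_{f_i/f_{i-1}}(q^{f_{i-1}})$ of the required degree.
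\item The terms with $r_{i+1}<r<r_i$ lie in $K_i$. There are $e_ir_i-\lfloor e_ir_{i+1}\rfloor-1$ possible values of $r$, with $q^{f_i}$ choices for each.
\end{itemize}
Dividing by $q^R$ counts the normalized types. Their total contribution is the summand of (\ref{eq:P}) without its denominators.

Every chain is uniquely obtained from a reduced one by adding nonnegative integers to the differences $r_j-r_{j+1}$. Adding $1$ to the $j$th difference multiplies the contribution by
$$q^{d_j-1}q^{-\kappa(1-1/d_j)}=q^{(d_j-1)(1-\kappa/d_j)}.$$
This is less than $1$, as $1<d_j\le n$. Summing the geometric series gives (\ref{eq:P}).
\end{proof}

\subsection{Proof of Theorem \ref{th:padic} for the loop quiver}
By Proposition \ref{pr:descent}, only those $X$ for which $K=K_X$ is a field contribute to Lemma \ref{le:Fourier}. Then $d=[K:F]$ divides $n$. Put $\theta=\frac dn\tr_{\ft/K}X$. Its conjugates are the averages of the eigenvalues of $X$ over the equivalence classes. So $X-\theta$ has depth at most $0$, and $(K,\theta)$ is a polar type.

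Conversely, take a polar type of degree $d\,|\,n$ and lift $\theta$ to $K$. The field $K$ embeds in $A$, uniquely up to conjugacy; let $B$ be its centralizer. A polar type has no nontrivial automorphisms. Hence $X_0\mapsto\theta+X_0$ is a bijection from the regular semisimple classes of depth at most $0$ in $B$ to the classes of type $\theta$ in $A$. It multiplies the measure $d[X]$ by
$$|\det(\ad X\,|\,A/B)|=q^{n^2w(\theta)}.$$
Moreover $\delta(X)\le r$ if and only if $\val\theta\ge-r$.

We now apply Proposition \ref{pr:descent}, then Lemma \ref{le:Fourier} for $B$ with $r=0$, and then (\ref{eq:volK}). The factor $q^{-r}$ cancels the translations by $\varpi^{-r}\cO/\cO$. Letting $r\to\infty$, we find
$$V^A=\sum_{\theta\text{ normalized},\ ef\,|\,n}q^{-\kappa w(\theta)}\,\frac{1-q^{-1}}{e(1-q^{-f})}\,Z_0^B .$$
On $B$, characteristic polynomials over $F$ are norms of those over $K$. So the restriction of $\eta$ to $B$ is given by the function $\eta_{e,f}(y')=\eta(\Nm_f(y')^{\oplus e})$ on $M_{n/d}(\F_{q^f})$.

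If $A$ has invariant $j/n$, then $B$ has invariant $dj/n$. Let $k(j)$ be the order of $dj/n$ in $\Q/\Z$. Lemmas \ref{le:zero} and \ref{le:count} give
\begin{equation}\label{eq:VA}
V^A=(1-q^{-1})\sum_{d=ef\,|\,n}\frac{P_{e,f}(q)}{d\,k(j)}\,\big\langle\eta_{e,f},\Nm_{k(j)}\log\St_{q^{fk(j)}}\big\rangle .
\end{equation}
Multiply by $\exp(2\pi i\,bj/n)$ and sum over $j\in\Z/n$. The terms indexed by $(e,f)$ depend only on $j$ modulo $n/d$, so they cancel unless $d\,|\,b$. In that case the Ramanujan sum formula gives, for $k\,|\,n/d$,
$$\frac1{dk}\sum_{j\,:\,k(j)=k}\exp(2\pi i\,bj/n)=\sum_{h\,|\,\gcd(k,b/d)}\frac{\mu(k/h)}{k/h}.$$
For fixed $h$, the sum over $k$ is now $\langle\eta_{e,f},\Nm_h\BPS_{q^{fh}}\rangle/(1-q^{-fh})$, by (\ref{eq:BPS}). This is the formula of Theorem \ref{th:padic}. \qed

\section{The other moduli spaces}

\subsection{Comparison of residue discs}
A point $y\in M_m(\F_q)$ defines a polystable object $\bigoplus_{i\in I}\cE_i^{m_i}$ over $\bar\F_q$. Its \textbf{type} is the set $I$, together with the sizes $n_i$, the multiplicities $m_i$ and the action of Frobenius.

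\begin{Proposition}\label{pr:transfer}
Fix $g$ and $n$, and let $p$ be sufficiently large. For $m\leq n$ and $y\in M_m(\F_q)$, the number $\St_q(y)$ and the integral of $\exp(2\pi i\,b\inv)$ over the residue disc of $y$ depend only on $F$, $b$ and the type of $y$. In particular, they are the same for the given family and for the loop quiver.
\end{Proposition}

\begin{proof}
Let $\Bbbk$ be the residue field of a polystable point of $R_m$ of characteristic zero, and let $\cE$ be the corresponding object. Define $H$, $U$ and $Q$ over $\Bbbk$ as in section \ref{se:inputs}(b).

\medskip\noindent\textbf{The local model exists over $\Bbbk$.}
Let $\Spec S$ be a Luna slice at $\cE$, defined over $\Bbbk$, with fixed point $\mathfrak m$. By section \ref{se:inputs}(b), its tangent cone is $Q$, and over $\bar\Bbbk$ its completion is equivariantly isomorphic to that of $Q$. So over $\bar\Bbbk$, each $S/\mathfrak m^j$ has an $H$-invariant derivation which is the identity on $\mathfrak m/\mathfrak m^2$. Such derivations are the solutions of a finite system of inhomogeneous linear equations. They therefore exist over $\Bbbk$, and can be chosen compatibly in $j$. Their eigenspaces give an equivariant isomorphism $\widehat S\cong\widehat{\cO}_{Q,0}$ over $\Bbbk$.

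This isomorphism is an element of $\Hom_H(U^*,S)\otimes_{S^H}\widehat{S^H}$ satisfying the finitely many equations of $Q$. By Artin approximation, there is a solution with the same linear term over an \'etale neighbourhood with residue field $\Bbbk$. The resulting map to $Q$ is an isomorphism on tangent cones, so it is \'etale at the fixed point. Now apply Luna's fundamental lemma (compare \cite{AHR}). We obtain a $\Bbbk$-scheme $W$ with a $\Bbbk$-point, pointed \'etale maps
$$(M_m)_\Bbbk\leftarrow W\to Q\git H,$$
and an isomorphism between the pull-backs of $\fM_m$ and $[Q/H]$. By section \ref{se:inputs}(c), the top form on $M_m^s$ and the Liouville form on the stable locus of $Q\git H$ differ by a unit on $W$.

\medskip\noindent\textbf{Spreading out.}
All of these data spread out over a locally closed subscheme of $R_m$, smooth over $\Lambda$, with function field $\Bbbk$. The polystable locus is constructible. By Noetherian induction, after localizing $\Lambda$, it is covered by finitely many such subschemes.

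The polystable points over $y$ form one orbit with connected stabilizers, which has an $\F_q$-point by Lang's theorem. By smoothness, this point lifts to an $\cO$-point of one of our subschemes. Pull the data back to $\cO$. The two \'etale maps identify the residue disc of $y$ with that of the vertex of $Q\git H$. This identification respects the measures, the Brauer classes, and the fibres of the stacks over the closed points.

\medskip\noindent\textbf{The model depends only on the type.}
Over $\cO$, the pair $(H,Q)$ and the Liouville form are determined by the algebra $\End\cE$ and the symplectic bimodule $U$. This structure is an \'etale form of the split one determined by $(I,n_i,m_i)$. The automorphism group of the split structure is smooth. Its subgroup acting trivially on $I$ is generated by general linear and symplectic groups, and so is connected. By Lang's theorem and Hensel's lemma, the form is determined by the action of Frobenius on $I$.
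\end{proof}

\begin{proof}[Proof of Theorem \ref{th:padic}]
We may assume that $\eta$ is the indicator function of a point $y$. The right hand side is a universal expression in the values $\St_{q^j}(y')$, where $y'$ is built from geometric summands of $y$. By Proposition \ref{pr:transfer}, both sides depend only on the type of $y$.

It remains to see that every type occurs for the loop quiver. For a Frobenius orbit in $I$ of length $j$, take the conjugates of the simple module $(a,\lambda,a',0,\dots,0)$. Here $a,a'$ generate $\Mat_{n_i}(\F_q)$ and $\lambda$ is a scalar of degree $j$ over $\F_q$. Since $q>n$, we can use non-conjugate scalars for different orbits. The theorem now follows from section \ref{se:loop}.
\end{proof}

\begin{Remark}
In family (2), and in family (3) in degree zero, let $M_n^0\subset M_n$ be the $SL_n$ moduli space. The tensor product map $M_n^0\times M_1\to M_n$ is \'etale. So Theorem \ref{th:padic} also determines the volume of every residue disc of $M_n^0$.
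\end{Remark}

\subsection{From volumes to Hodge numbers}\label{se:Hodge}

\begin{proof}[Proof of Theorem \ref{th:main}]
Spread out a log resolution of $M_n$ over $\Lambda$. Every homomorphism $\Lambda\to\F_q$ lifts to the Witt vectors $\cO$, because $\Lambda$ is smooth. The change of variables formula (see \cite{It}) gives
$$q^{\kappa+1}\,\nu\big(M_n(\cO)^\natural\big)=\sum_J|D_J^\circ(\F_q)|\prod_{j\in J}\frac{q-1}{q^{a_j+1}-1}.$$
So Theorem \ref{th:padic}, with $b=0$ and $\eta=1$, is the point-counting version of the desired identity.

For a quasi-projective $Y$, Newton's identities express $|Y(\F_{q^k})|$ as a polynomial in the numbers of $\F_q$-points of the symmetric powers of $Y$. The same polynomial expresses $E(Y)(u^k,v^k)$ in terms of their E-polynomials. After clearing denominators, which are polynomials in $q$, we thus have two classes in the Grothendieck ring of $\Lambda$-schemes with equal point counts for all $\Lambda\to\F_q$. By Katz's theorem \cite[Appendix]{HRV}, such classes have equal E-polynomials.
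\end{proof}

\section{Euler numbers and examples}

The stringy Euler number $e_{st}$ is the limit of $E_{st}$ as $u,v\to1$. Let $J_2(m)=m^2\prod_{l|m}(1-l^{-2})$, with $l$ running over primes.

\begin{Corollary}
For $d\,|\,n$, define rational numbers $\beta_d$ by $\beta_1=1$ and
$$(d-1)(\kappa-d)\,\beta_d=\sum_{d'|d,\ d'<d}d'^{\,2}J_2(d/d')\,\beta_{d'}\qquad(d>1).$$
Then
$$e_{st}(M_n)=\sum_{dh\,|\,n}\frac{\beta_d}{h}\,\Omega_{n/dh}(1,1).$$
For $n$ prime, this equals $\Omega_n(1,1)+\frac{g}{(g-1)n-1}\,\Omega_1(1,1)$.
\end{Corollary}

\begin{proof}
By Theorem \ref{th:main}, we must show that $\beta_d=\sum_{ef=d}P_{e,f}(1)/f$. Let $\varphi$ be Euler's function, and put $e'=e_i/e_{i-1}$ and $f'=f_i/f_{i-1}$. As $q\to1$, the $i$th factor in (\ref{eq:P}) tends to
$$\frac{f_{i-1}\,\varphi(f')/f'}{(d_i-1)(\kappa/d_i-1)}.$$
A reduced chain is determined by the $f_i$ and the classes of the $r_i$ in $\Q/\Z$. Given $e'$, there are $e_{i-1}\varphi(e')$ choices for the class of $r_i$. Since $\sum_{e'f'=m}\varphi(e')\varphi(f')/f'=J_2(m)/m$, the step from $d_{i-1}$ to $d_i$ has total weight
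$$\frac{d_{i-1}^2J_2(d_i/d_{i-1})}{(d_i-1)(\kappa-d_i)}.$$
This gives the recursion.
\end{proof}

\begin{Example}
Take $g=n=2$, where a crepant resolution exists. Example \ref{eg:prime} becomes
$$E_{st}(M_2)=\LL^5\big(\Omega_2+\Omega_1(u^2,v^2)+\Omega_1\big).$$
For the loop quiver, $\Omega_1=\LL^2$ and $\Omega_2=\LL^5+\LL^3$, and we get $\LL^7(1+\LL+\LL^2+\LL^3)$. This is the E-polynomial of the known resolution, the product of $\mathbb A^4$ with the cotangent bundle of the Lagrangian Grassmannian of $\C^4$ (see \cite{LS}).

For a K3 surface $S$, $\chi$-independence predicts that $\Omega_m(1,1)$ is the Euler number of $S^{[m^2+1]}$. Inserting these values gives $176256+2\cdot324=176904$. This agrees with the Euler number of O'Grady's tenfold \cite{Mo2}.
\end{Example}

\begin{Example}
Take the loop quiver with $g=2$ and $n=3$. The Kac polynomial is $\Omega_3=\LL^{10}+\LL^8+\LL^7+\LL^6+\LL^5+\LL^4$, and so
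\begin{align*}
E_{st}(M_3)&=\LL^{10}\Big(\Omega_3+\frac{\LL^2-\LL+1}{\LL^2+1}\,\LL^6+\frac{\LL}{\LL^2+1}\,\LL^2\Big)\\
&=\LL^{20}+\LL^{18}+\LL^{17}+2\LL^{16}+\LL^{14}+\LL^{13}.
\end{align*}
This is a polynomial with nonnegative coefficients, although $M_3$ has no crepant resolution. So the polynomiality test used in rank two \cite{CK,KY} does not detect the absence of a resolution here.
\end{Example}

\end{document}
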